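\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Geometric optics plane waves through caustics]{Geometric optics plane wave spaces converge exponentially through caustics, uniformly in the frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract.} We study the approximation of time-harmonic waves in a nontrapping Gevrey medium, in any dimension, by functions that are elementwise sums of terms $ae^{i\omega\tau}$ with polynomial amplitudes $a$. For the scattering of a plane wave we construct a curved mesh and a set of real phases, both independent of the frequency $\omega$, such that $N$ degrees of freedom give an $L^2$ error at most $C\exp(-cN^{\gamma})$ for all $\omega\ge1$ simultaneously. No assumption is made on the caustics. We also show that the Green function is approximated to accuracy $\varepsilon$ in operator norm by a kernel of the same form, with polynomial phases and with a number of parameters polynomial in $\log(\omega/\varepsilon)$. This yields spaces of polylogarithmic dimension for nonhomogeneous problems with oscillatory and discontinuous sources. Error estimates are given for a least squares method in these spaces.

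\section{Introduction}

Let $d\ge2$ and $\omega\ge1$. This paper concerns the Helmholtz equation with a variable wave number,
\begin{equation}\label{helm}
\left\{\begin{aligned}
&\mathcal Lu=-(\Delta+\omega^2\xi(x))u=f\quad\text{in }\R^d,\\
&(\partial_{|x|}-i\omega)u=o(|x|^{(1-d)/2})\quad\text{as }|x|\to\infty .
\end{aligned}\right.
\end{equation}
Here $\xi$ is the inverse square of the wave speed, and $b=\xi-1$ is supported in the cube $D=(-1,1)^d$. We write $u=Rf$ for the solution. The basic example is the total field generated by a plane wave,
\begin{equation}\label{total}
u_\omega=e^{i\omega x_1}+R(\omega^2b\,e^{i\omega x_1}).
\end{equation}

Piecewise polynomials need of the order of $\omega^d$ unknowns to resolve such a field. With a fixed degree the pollution effect forces still more, while the $hp$ method attains this order \cite{MS,LSW}. Plane wave methods build the oscillation into the basis, and were adapted to variable media in \cite{ID}. Hu and Wang \cite{HW} proposed \emph{geometric optics plane waves} (GOPWs), that is, basis functions $ae^{i\omega\tau}$ in which $a$ and $\tau$ are polynomials obtained from the transport and eikonal equations. Their elements are no larger than a fixed number of wavelengths, so in two dimensions the spaces have dimension at least of order $\omega^2$. They also point out that the known ways of avoiding pollution with a fixed number of local basis functions require advance knowledge of the directions of propagation.

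Such knowledge is supplied by the rays. Phases computed from rays were put into finite element spaces by Giladi and Keller \cite{GK}. The methods of \cite{FQZZ,HW2} learn the ray directions numerically and use $O(\omega^d)$ unknowns. For general smooth media, the smallest spaces with proved error bounds that we know are those of Chaumont-Frelet, Dolean and Ingremeau \cite{CDI}. They consist of coherent states and have dimension $O(\omega^{d-1/2+\epsilon})$; see \cite{CIP} for a related Galerkin method. Asymptotic methods \cite{Lu,MF,Va1} have no such growth, but they do not converge at a fixed frequency. Convergent methods with only polylogarithmic growth are known for certain obstacles in a homogeneous medium, such as convex polygons, where the phases are explicit \cite{CGLS,HLM}.

It is therefore natural to ask whether the geometric optics ansatz can give, in a variable medium, a convergent discretization whose size does not depend on $\omega$. The obstacle is the presence of caustics. There the number of rays changes, the amplitudes blow up, and boundary layers appear whose width and shape depend on $\omega$ and on the type of the singularity.

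We show that the answer is yes for every nontrapping Gevrey medium. There is one mesh and one set of phases, with $O((\log\frac1\varepsilon)^\kappa)$ degrees of freedom, that approximates $u_\omega$ within $\varepsilon$ in $L^2(D)$ for all $\omega\ge1$ (Theorem \ref{thm1}). The caustics may be arbitrarily degenerate. We also show that the solution operator has a GOPW kernel of size polynomial in $\log(\omega/\varepsilon)$ (Theorem \ref{thm2}), and deduce the corresponding result for nonhomogeneous problems (Theorem \ref{thm3}).

The main tool is Proposition \ref{integ}: piecewise GOPW functions are stable under integration in some of their variables, up to an exponentially small error and a polynomial increase in complexity. A qualitative theory of integration for oscillatory subanalytic functions is due to Cluckers, Comte, Miller, Rolin and Servi \cite{CCMRS}. Our cell decomposition follows the projection scheme of Collins \cite{Co}. It is an elementary relative of the analytic parametrizations of Yomdin \cite{Yo} and of Binyamini and Novikov \cite{BN}, to whom the idea of complex cells with polynomial bounds belongs. Separating oscillatory from nonoscillatory pieces and expanding at endpoints is familiar from oscillatory quadrature \cite{IN,GHH}. Our wave packet estimates are of the kind developed in \cite{CR,HJ}. At very high frequencies we start from a theorem of Vainberg \cite{Va1}.

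Section \ref{s2} defines the spaces and states their approximation properties, which are proved in Section \ref{s3}. Section \ref{s4} gives a variational formulation and its error estimates.

\section{Geometric optics plane waves on curved elements}\label{s2}

We make two assumptions throughout.
\begin{itemize}
\item[(H1)] $\xi$ is positive and Gevrey of some order $s>1$: $|\partial^\alpha\xi|\le C^{|\alpha|+1}(|\alpha|!)^s$.
\item[(H2)] The medium is nontrapping: every solution of
\begin{equation}\label{rays}
\dot Q=P,\qquad \dot P=\tfrac12\nabla\xi(Q)
\end{equation}
with $|P|^2=\xi(Q)$ satisfies $|Q(t)|\to\infty$ as $t\to\infty$.
\end{itemize}
``Gevrey'' always refers to the order $s$. This class contains cutoff functions. It is stable, with uniform constants, under products, composition, local inversion and the solution of ordinary differential equations with parameters. The Fourier transform of a compactly supported Gevrey function is $O(\exp(-c|k|^{1/s}))$. See \cite{Ko,Ro} for these facts.

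We also use the nontrapping estimate \cite{Va2,Bu}: for each fixed ball $\mathcal B$ and all $f$ supported in $\mathcal B$,
\begin{equation}\label{res}
\omega\|Rf\|_{L^2(\mathcal B)}+\|Rf\|_{H^1(\mathcal B)}\le C\|f\|_{L^2},\qquad\omega\ge1 .
\end{equation}
It holds in particular for the operator $R_0$ corresponding to $\xi\equiv1$. We have
\begin{equation}\label{resid}
R-R_0=\omega^2RbR_0=\omega^2R_0bR .
\end{equation}
Constants $C,c>0$ may depend on $\xi$, $d$ and $s$, but never on $\omega$ or on the accuracy.

\subsection{The geometric optics ansatz}

For $y\in\R^{d-1}$ let $(Q,P)(t,y)$ solve \eqref{rays} with $Q=(t,y)$ and $P=e_1$ for $t\le-1$. These rays fill a Lagrangian manifold $\Lambda\subset\R^{2d}$. By (H2), the part of $\Lambda$ lying over $\overline D$ is compact. Where $\Lambda$ is the graph of $\nabla\tau$, the function $\tau$ solves the eikonal equation
\begin{equation}\label{eik}
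|\nabla\tau|^2=\xi .
\end{equation}
The caustic is the set of critical values of the projection of $\Lambda$ to the $x$ variable.

Vainberg's theorem (\cite{Va1}, \cite[Chapter XI]{Va2}) expresses $u_\omega$ by Maslov's canonical operator on $\Lambda$. We need only its leading term. Up to an error $O(\omega^{-1})$ in $L^2(D)$, the field $u_\omega$ is a fixed finite sum of integrals
\begin{equation}\label{maslov}
\mathcal I[a](x)=\Big(\frac{\omega}{2\pi}\Big)^{d''/2}\int_{\R^{d''}}e^{i\omega(G(x',\eta)+x''\cdot\eta)}a(x',\eta)\,d\eta .
\end{equation}
In each of them $x=(x',x'')\in\R^{d-d''}\times\R^{d''}$ is a splitting of the coordinates, with $0\le d''\le d$. The variables $Y=(x',\eta)$, with $\eta=p''$, are local coordinates on $\Lambda$ in a neighbourhood of a closed box $U$. The real function $G$ generates $\Lambda$, in the sense that $x''=-\nabla_\eta G$ and $p'=\nabla_{x'}G$. The amplitude $a$ is supported in the interior of $U$ and does not depend on $\omega$. It is the product of a constant of modulus one, a member of a partition of unity, and $|\det\partial(t,y)/\partial Y|^{1/2}$. We choose a Gevrey partition of unity, so that $G$ and $a$ are Gevrey.

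\subsection{Construction of the discrete spaces}

Our measure of complexity counts the description of the elements as well as the unknowns. Call a real polynomial an \emph{$M$-polynomial} if its degree is at most $M$ and its coefficients are integer multiples of $2^{-M}$ of modulus at most $2^M$.

\begin{definition}\label{sys}
A GOPW system of complexity $M$ on a cube in $\R^n$ is a list $\Sy$ of at most $M$ pairs $(\Omega_j,\tau_j)$. Each $\Omega_j$ is the part of the cube defined by at most $M$ inequalities $\Gamma>0$, where the $\Gamma$ are $M$-polynomials. Each phase $\tau_j$ is a smooth real function on $\Omega_j$. The system is called polynomial if all $\tau_j$ are $M$-polynomials. We set
\[
V_\omega(\Sy)=\Big\{\sum_j\one_{\Omega_j}a_je^{i\omega\tau_j}:\ a_j\text{ complex polynomials of degree at most }M\Big\}.
\]
We write $V^\flat_\omega(\Sy)$ for the subset in which all coefficients of the $a_j$ have modulus at most $2^M$.
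\end{definition}

A system does not depend on $\omega$, and $\dim V_\omega(\Sy)\le M(M+1)^n$. It also defines a finite element space in the usual sense. Take as elements the nonempty sets on which all the polynomials $\Gamma$ have given strict signs, discarding those $\Gamma$ that vanish identically. These sets partition the cube up to a null set, and there are at most $CM^{3n}$ of them \cite{Wa}. On each element, use the functions $x^\alpha e^{i\omega\tau_j}$, $|\alpha|\le M$, for those $j$ for which $\Omega_j$ contains the element. The resulting discontinuous space contains $V_\omega(\Sy)$ and has dimension at most $CM^{4n+1}$. Its basis functions have the form used in \cite{HW}. The elements, however, are curved, and their size is not tied to the wavelength.

\subsection{Approximation properties}

In the following statements $\kappa$ depends only on $d$ and $s$.

\begin{theorem}\label{thm1}
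For every integer $L\ge1$ there is a GOPW system $\Sy_L$ on $D$, of complexity at most $CL^\kappa$, such that
\[
\sup_{\omega\ge1}\ \inf_{v\in V_\omega(\Sy_L)}\|u_\omega-v\|_{L^2(D)}\le2^{-L}.
\]
Each phase of $\Sy_L$ is a polynomial or an exact solution of \eqref{eik}. Consequently, with at most $N$ degrees of freedom the error is at most $C\exp(-cN^\gamma)$ for all $\omega\ge1$, where $\gamma=\gamma(d,s)>0$.
\end{theorem}

\begin{theorem}\label{thm2}
For every integer $M\ge2$ there is a polynomial GOPW system $\mathfrak G$ on $D\times D$, of complexity at most $CM^\kappa$, with the following property. For each $1\le\omega\le2^M$ there is a kernel $k_\omega\in V_\omega^\flat(\mathfrak G)$ such that
\[
\Big\|Rf-\int_Dk_\omega(\cdot,y)f(y)\,dy\Big\|_{L^2(D)}\le2^{-M}\|f\|_{L^2(D)}\qquad\forall f\in L^2(D).
\]
\end{theorem}

\begin{theorem}\label{thm3}
Let $\mathfrak F$ be a polynomial GOPW system of complexity $M\ge2$ on $D$. There is a polynomial GOPW system $\Sy$ on $D$, of complexity at most $CM^\kappa$, such that for all $1\le\omega\le2^M$ and all $f\in V^\flat_\omega(\mathfrak F)$,
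\[
\inf_{v\in V_\omega(\Sy)}\|Rf-v\|_{L^2(D)}\le2^{-M}.
\]
\end{theorem}

\begin{remark}
Taking $M$ proportional to $\log\omega$ in Theorem \ref{thm3} makes the error smaller than any prescribed power of $\omega^{-1}$, at polylogarithmic cost in unknowns. The caustic layers are then resolved. The source may jump across algebraic surfaces with edges and corners, so the waves diffracted there are included.
\end{remark}

\begin{remark}
The sets and phases are constructed from the ray equations, from $\mathfrak F$, and from a priori bounds. No solution of \eqref{helm} is needed to define them. The exponent $\kappa$ given by the proof is large, and we do not track it.
\end{remark}

\section{Proof of the approximation properties}\label{s3}

For a target error $\varepsilon$ there are three ranges of frequency. If $\omega$ is below a power of $\log\frac1\varepsilon$, polynomials suffice. If $\omega$ is above a power of $1/\varepsilon$, the waves near the caustic carry little energy and can be discarded. The difficulty lies between these ranges, where the caustic layers must be resolved and no normal form is available. There we write the solution as an oscillatory integral, replace its data by polynomials of polylogarithmic degree, and integrate one variable at a time.

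Given $M\ge2$, the letter $B$ denotes an integer bounded by $CM^\kappa$, where $\kappa$ depends only on $s$ and on the number of variables. Its value may increase from one occurrence to the next. Every statement proved for $M$ can be applied with $B$ in place of $M$. Accuracies of the form $2^{-B}$ are always chosen after the bounds that they have to offset.

\subsection{Integration of GOPW functions}

\begin{lemma}\label{poly}
Fix $r,\sigma\ge0$. Let $F$ be smooth on a closed box in $[-B,B]^n$ with sides at least $1/B$, and suppose that $|\partial^\alpha F|\le2^B(B|\alpha|^\sigma)^{|\alpha|}$ for all $\alpha$. Then $F$ is within $2^{-M}$ in $C^r$ of a polynomial of degree at most $B$ with coefficients at most $2^B$. If $F$ is real, this can be taken to be a $B$-polynomial.
\end{lemma}

\begin{proof}
Rescale the box to $[-1,1]^n$. By Fa\`a di Bruno's formula, the $k$-th derivative of $F(\cos\theta_1,\dots,\cos\theta_n)$ in any one variable is at most $2^B(Bk^{\sigma+1})^k$. The Chebyshev coefficient with index $\nu\neq0$ is therefore at most $2^B(Bk^{\sigma+1}/|\nu|_\infty)^k$. The corresponding Chebyshev polynomial has $C^r$ norm at most $C|\nu|^{2r}$ and coefficients at most $3^{|\nu|}$. Truncate the series at $|\nu|_\infty\le N_0=4Bk^{\sigma+1}$. The error is at most $C2^B4^{-k}N_0^{2r+n}$, which is small enough for some $k$ polynomially bounded in $M$. Finally, round the coefficients.
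\end{proof}

Let $I=(-1,1)$ and $\D=\{y\in\mathbb C:|y|<4\}$. By Cauchy's estimates, Lemma \ref{poly} applies on $\overline I^n$ to holomorphic functions on $\D^n$ that are bounded by $2^B$.

A \emph{chart} is a map $X$ on $\D^n$ of the triangular form
\[
X_j(y)=\alpha_j(y_1,\dots,y_{j-1})+y_j\,\beta_j(y_1,\dots,y_{j-1}),\qquad j=1,\dots,n .
\]
We require that $\alpha_j,\beta_j$ are holomorphic, that $\alpha_j$ is real and $\beta_j$ is positive at real points, and that $|\alpha_j|$, $|\beta_j|$, $|\beta_j|^{-1}\le2^B$. The \emph{cell} of the chart is $X(I^n)$. The first $n'$ components of a chart form a chart in $n'$ variables.

Charts can be subdivided. Suppose that $F$ is holomorphic and $2^{-B}\le|F|\le2^B$ on $\D^n$. Then $\log|F|$ is harmonic in each variable and bounded by $B$, so $|\nabla\log F|\le CB$ on the polydisc of radius $2$. Cut $I^n$ into $N^n$ equal cubes with centres $y^0$, where $N$ is a large multiple of $B$, and substitute $y^0+y/N$ for $y$. This replaces $X$ by $N^n$ charts, on each of which
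\begin{equation}\label{const}
|F(y)/F(0)-1|\le1/100\qquad(y\in\D^n).
\end{equation}
The same $N$ works for all functions $F$ with these bounds.

\begin{lemma}\label{cells}
Given at most $M$ nonzero $M$-polynomials $\Gamma_i$ in $n$ variables, there are at most $B$ charts with the following properties. Their cells are disjoint, lie in $I^n$, and cover $I^n$ up to a set of measure at most $2^{-M}$. For each of them, $2^{-B}\le|\Gamma_i\circ X|\le2^B$ on $\D^n$ for all $i$.
\end{lemma}

\begin{proof}
The upper bounds are automatic, so a lower bound for a product gives one for each factor. It therefore suffices to treat one nonzero polynomial $\Gamma$ of degree at most $B$ with integer coefficients at most $2^B$. We use induction on $n$, the case $n=0$ being trivial.

Write the variables as $(x,\theta)\in\R^{n-1}\times\R$ and multiply $\Gamma$ by $\theta^2-1$. Let $m$ be its degree in $\theta$, $c(x)$ its leading coefficient and $\theta_i$ its roots. The resultant
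\[
\Gamma^+(x,\theta)=\operatorname{Res}_\eta\big(\Gamma(x,\eta),\Gamma(x,2\theta-\eta)\big)=c(x)^{2m}\prod_{i,j}(2\theta-\theta_i-\theta_j)
\]
is an integer polynomial. Its roots include those of $\Gamma$ and, for real $x$, their real parts. Let $\Gamma^\flat$ be the product of the distinct irreducible factors of $\Gamma^+$ in $\mathbb Z[x,\theta]$ that involve $\theta$. Where $c(x)\ne0$ it has the same roots as $\Gamma^+$. Let $c^\flat(x)$ be its leading coefficient and $\Delta(x)\not\equiv0$ its discriminant. All these polynomials have degree at most $B$ and coefficients at most $2^B$. Indeed, resultants and discriminants come from determinants of order at most $B$, and the coefficients of a factor are controlled by Mahler's inequality \cite{Ma}.

Apply the induction hypothesis to $c\,c^\flat\Delta$, with exceptional measure $2^{-M-2}$, and let $X'$ be one of the charts obtained. The roots $\rho_i(y)$ of $\Gamma^\flat(X'(y),\cdot)$ are simple, and hence holomorphic on $\D^{n-1}$. The lower bound on $c^\flat$ gives $|\rho_i|\le2^B$. The lower bound on $\Delta$ then gives $|\rho_i-\rho_j|\ge2^{-B}$ for $i\ne j$. After subdivision, all these differences satisfy \eqref{const}. Moreover
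\begin{equation}\label{factor}
\Gamma(X'(y),\theta)=c(X'(y))\prod_i(\theta-\rho_i(y))^{m_i}
\end{equation}
with constant exponents $m_i\ge0$. Complex conjugation permutes the $\rho_i$, so a root that is real at $y=0$ is real at all real $y$.

The real roots in $[-1,1]$, which include $\pm1$, cut the fibre into intervals. Let $r(y)<r'(y)$ be two consecutive ones and put $\ell=r'-r$. We treat the half $\theta=r+\sigma\ell$, $0<\sigma<1/2$; the other half is symmetric. Omit $\sigma<2^{-M-n-2}$. Split the rest into dyadic intervals, and split each of these into five equal parts. Each part has the form $(\delta-\delta',\delta+\delta')$ with $2^{-B}\le\delta'\le\delta/10$. Extend $X'$ to a chart by
\[
X_n=r+\sigma\ell,\qquad\sigma=\delta+\delta'y_n .
\]
There are at most $B$ such charts in all. Their cells are disjoint and miss a set of measure at most $2^{-M}$.

It remains to bound \eqref{factor} from below. Let $m_i>0$ and put $w=(\rho_i-r)/\ell$. By \eqref{const}, $|w(y)-w(0)|\le0.03\,|w(0)|$. The real part of $\rho_i(0)$ is a root of $\Gamma^\flat(X'(0),\cdot)$, so $\operatorname{Re}w(0)\notin(0,1)$. Since $\delta\le1/2$, this implies $|w(0)-\delta|\ge\max(\delta,|w(0)|/2)$. On $\D^n$ we have $|\sigma-\delta|\le0.4\,\delta$, and hence
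\[
|w(y)-\sigma|\ge0.94\,|w(0)-\delta|-0.4\,\delta\ge\delta/2 .
\]
Thus $|X_n-\rho_i|\ge\delta|\ell|/2\ge2^{-B}$, which completes the induction.
\end{proof}

The next lemma returns from chart coordinates to polynomials in the physical variables.

\begin{lemma}\label{inv}
Let $X$ be a chart with cell $K$. There is a map $\Xi$, whose components are $B$-polynomials, such that the set $K^*=\{x:\Xi(x)\in I^n\}$ satisfies
\[
|K\triangle K^*|\le2^{-M},\qquad|X\circ\Xi-\mathrm{id}|\le2^{-M}\text{ on }K^*,\qquad|\Xi-X^{-1}|\le2^{-M}\text{ on }K\cap K^* .
\]
\end{lemma}

\begin{proof}
Approximate $\alpha_j$ and $1/\beta_j$ on the real cube, within $\epsilon$, by polynomials $\tilde\alpha_j$ and $\tilde\gamma_j$ from Lemma \ref{poly}. Define recursively
\[
\Xi_j(x)=\big(x_j-\tilde\alpha_j(\Xi_1,\dots,\Xi_{j-1})\big)\,\tilde\gamma_j(\Xi_1,\dots,\Xi_{j-1}).
\]
For small $\epsilon$, the triangular form shows that $\Xi$ maps $K^*$ bijectively onto $I^n$, with inverse $\tilde X_j=\tilde\alpha_j+y_j/\tilde\gamma_j$.

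In the following bounds $B$ does not depend on $\epsilon$. We have $|X-\tilde X|\le2^B\epsilon$. Solving the triangular system gives $|y-y'|\le2^B|X(y)-X(y')|$ on $I^n$. These two bounds give the last two assertions. If $y$ is at distance more than $2^B\epsilon$ from $\partial I^n$, induction on $j$ gives $|\Xi_j(X(y))-y_j|\le2^B\epsilon$, so $X(y)\in K^*$. Hence $|K\setminus K^*|\le2^B\epsilon$. The Jacobians $\prod\beta_j$ and $\prod\tilde\gamma_j^{-1}$ differ by at most $2^B\epsilon$, and so do $|K|$ and $|K^*|$. Now take $\epsilon=2^{-B}$ small enough.
\end{proof}

\begin{proposition}\label{integ}
Let $\Sy$ be a polynomial GOPW system of complexity $M$ on a fixed cube in $\R^n_x\times\R^m_\theta$. There is a polynomial system $\Sy'$ of complexity $B$ on the projected cube with the following property. For every $1\le\omega\le2^M$ and every $F\in V_\omega^\flat(\Sy)$, the function $\int F(\cdot,\theta)\,d\theta$ is within $2^{-M}$ in $L^2$ of an element of $V^\flat_\omega(\Sy')$.
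\end{proposition}

\begin{proof}
Since $m$ is fixed, it suffices to treat $m=1$ and iterate. By linearity we may assume that $F=\one_\Omega ae^{i\omega\tau}$. After enlarging the cube and scaling by a power of two, we may also assume that it is $I^{n+1}$.

Apply Lemma \ref{cells} to the polynomials defining $\Omega$, and to $\partial_\theta\tau$ if this is not identically zero. Since $|F|\le2^B$, the uncovered set can be made so small that its contribution is admissible. Each cell is contained in $\Omega$ or disjoint from it.

Consider a chart $X(y,\sigma)$, $y\in\D^n$, $\sigma\in\D$, whose cell lies in $\Omega$. Let $X'$ be its first $n$ components and $K=X'(I^n)$. At the point $x=X'(y)\in K$ the cell contributes
\begin{equation}\label{one}
\int_{-1}^1g(y,\sigma)e^{i\omega\Phi(y,\sigma)}\,d\sigma,\qquad g=\beta_{n+1}\,a\circ X,\quad\Phi=\tau\circ X .
\end{equation}
Both $g$ and $\Phi$ are holomorphic and bounded by $2^B$. After subdivision, $\partial_\sigma\Phi=\beta_{n+1}(\partial_\theta\tau)\circ X$ either vanishes identically or satisfies \eqref{const}. Choose an integer $k\le B$ such that $2^{-k}\sup|g|$, summed over all cells, is an admissible error for every allowed amplitude $a$.

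If $\omega|\partial_\sigma\Phi(0)|\le4k$, then \eqref{one} equals $A_+(y)e^{i\omega\Phi(y,1)}$, where
\[
A_+(y)=\int_{-1}^1g(y,\sigma)e^{i\omega(\Phi(y,\sigma)-\Phi(y,1))}\,d\sigma .
\]
This function is holomorphic on $\D^n$ and bounded by $2e^{9k}\sup|g|\le2^B$.

Otherwise $\omega|\partial_\sigma\Phi|\ge2k$ on $\D^{n+1}$. Put $g_0=g$ and $g_{l+1}=-\partial_\sigma\big(g_l/(i\omega\partial_\sigma\Phi)\big)$. Cauchy's estimate on the discs $|\sigma|\le3-l/k$ gives $|g_l|\le2^{-l}\sup|g|$ there, for $l\le k$. Integrating by parts $k$ times, we find that \eqref{one} equals
\[
\Big[e^{i\omega\Phi}\sum_{l<k}\frac{g_l}{i\omega\partial_\sigma\Phi}\Big]_{\sigma=-1}^{\sigma=1}+O(2^{-k}\sup|g|).
\]

In both cases, up to an admissible error, \eqref{one} is $\sum_\pm A_\pm(y)e^{i\omega\Phi(y,\pm1)}$ with $A_\pm$ holomorphic and bounded by $2^B$. The two phases do not depend on $\omega$ or $a$. Apply Lemma \ref{inv} to $X'$, and Lemma \ref{poly} to $A_\pm$ and $\Phi(\cdot,\pm1)$, all with accuracy $2^{-B}$. Denote the approximating polynomials by $\tilde A_\pm$ and $\tilde\Phi_\pm$. Since $\omega\le2^M$, the contribution of the cell is within any prescribed $2^{-B}$ in $L^2$ of
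\[
\sum_\pm\one_{K^*}\,(\tilde A_\pm\circ\Xi)\,e^{i\omega\tilde\Phi_\pm\circ\Xi}.
\]
The pairs $(K^*,\tilde\Phi_\pm\circ\Xi)$, taken over all cells, form $\Sy'$.
\end{proof}

\subsection{Wave packets}

We next represent $R$ by oscillatory integrals whose amplitudes satisfy Gevrey bounds. For $0<\lambda\le1$ put
\[
\hbar=\lambda/\omega,\qquad V=-\tfrac12\lambda^2\xi,\qquad H=-\tfrac12\hbar^2\Delta+V,
\]
so that $\mathcal L=2\hbar^{-2}H$. In this subsection and the next, $(Q,P,\mathcal S)(t,q,p)$ denotes the solution of
\[
\dot Q=P,\quad\dot P=-\nabla V(Q),\quad\dot{\mathcal S}=\tfrac12|P|^2-V(Q),\qquad(Q,P,\mathcal S)|_{t=0}=(q,p,0).
\]
The energy is $E=\frac12|p|^2+V(q)$.

There are $e_0\in(0,1]$ and an integer $T\ge2$ such that, if $\lambda=1$, $|q|_\infty\le2$ and $|E|\le e_0$, then
\begin{equation}\label{escape}
P(t)\cdot(Q(t)-x)>2\qquad\text{for all }x\in\overline D,\ t\ge T-1 .
\end{equation}
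Indeed, by (H2) each trajectory with $E=0$ is eventually a straight line, and so satisfies this inequality at some time. The inequality is an open condition and persists at all later times, so \eqref{escape} follows by compactness.

Fix an integer $p_0$ with $p_0^2\ge\max\xi+2$. Let $\mu=(t,q,p)$ range over the box
\[
\mathcal U=\{0\le t\le T,\ |q|_\infty\le2,\ |p|_\infty\le4p_0\}.
\]
On this box $Q,P,\mathcal S$ are Gevrey, uniformly in $\lambda$. Fix a Gevrey function $g$ supported in the unit ball with $\int g=1$. Define the wave packet
\[
w(t)=e^{-itH/\hbar}w(0),\qquad w(0,x)=\hbar^{-d/4}e^{ip\cdot(x-q)/\hbar}g\big((x-q)/\sqrt\hbar\big),
\]
and define its profile $\psi$ by
\begin{equation}\label{packet}
w(t,x)=\hbar^{-d/4}e^{i(\mathcal S+P\cdot(x-Q))/\hbar}\psi(z;\mu),\qquad z=(x-Q)/\sqrt\hbar .
\end{equation}
Substitution shows that $\psi=g$ at $t=0$ and
\[
i\partial_t\psi=(-\tfrac12\Delta_z+W)\psi,\qquad W=\hbar^{-1}\big(V(Q+\sqrt\hbar z)-V(Q)-\sqrt\hbar\,\nabla V(Q)\cdot z\big).
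\]
By Taylor's formula and (H1), with $l=|\beta|+|\gamma|$,
\begin{equation}\label{W}
|\partial_z^\beta\partial_\mu^\gamma W|\le C^{l+1}(l!)^s(1+|z|)^{(2-|\beta|)_+}.
\end{equation}

\begin{lemma}\label{profile}
Uniformly in $\omega$, $\lambda$ and $\mu\in\mathcal U$, we have
\[
\|z^\alpha\partial_z^\beta\partial_\mu^\gamma\psi\|_{L^2(\R^d)}\le C(Ck^s)^k,\qquad k=|\alpha|+|\beta|+2|\gamma| .
\]
In particular, $|\partial^\alpha_{z,\mu}\psi|\le C(C|\alpha|^{2s})^{|\alpha|}$ and $|\psi|+|\nabla_z\psi|\le C\exp(-c|z|^{1/s})$.
\end{lemma}

\begin{proof}
All derivatives of $V$ are bounded, so $\psi$ is a smooth function of $\mu$ with values in the Schwartz space. To treat $t$ as a parameter, put $\Psi(r)=\psi(\cdot\,;rt,q,p)$ for $0\le r\le1$. Then
\[
i\partial_r\Psi=(-\tfrac t2\Delta+W_1)\Psi,\qquad W_1=tW(z;rt,q,p),
\]
and $W_1$ also satisfies \eqref{W}. Call $|\alpha|+|\beta|+2|\gamma|$ the weight of $\mathcal Z=z^\alpha\partial_z^\beta\partial_\mu^\gamma$. Fix $k\ge1$, let $\rho=C_1k^s$ with $C_1$ large, and set
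\[
\mathcal N(r)=\max\big\{\rho^{-j}\|\mathcal Z\Psi(r)\|_{L^2}:\ \mathcal Z\text{ has weight }j\le k\big\}.
\]
Then $\mathcal N(0)\le C$.

Let $\mathcal Z$ have weight $j\le k$. Its commutator with $t\Delta$ consists of terms of weight $j$ with total coefficient $O(k)$, and terms of weight $j-2$ with total coefficient $O(k^2)$. In its commutator with $W_1$, consider the terms in which $l\ge1$ derivatives fall on $W_1$. Their binomial coefficients sum to at most $k^l/l!$. By \eqref{W}, such terms have weight at most $j$ if $l=1$, and at most $j-l$ if $l\ge2$. The whole commutator applied to $\Psi$ therefore has norm at most
\[
C\Big(k+k^2\rho^{-2}+\sum_{l\ge2}(Ck^s/\rho)^l\Big)\rho^j\mathcal N\le Ck\rho^j\mathcal N .
\]
Since $-\frac t2\Delta+W_1$ is symmetric, it follows that $\mathcal N(r)\le\mathcal N(0)+Ck\int_0^r\mathcal N$. Gronwall's inequality gives $\mathcal N(1)\le Ce^{Ck}$, which is the first assertion. The pointwise bounds follow from Sobolev's inequality and, for the last one, optimization in $k$.
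\end{proof}

Call a quantity \emph{negligible} if it is $O(\exp(-c\hbar^{-1/(4s)}))$, uniformly in all parameters. Multiplication by a fixed power of $\hbar^{-1}$ or of $\omega$ preserves this property. Fix a Gevrey function $\chi(t)$ equal to $1$ for $t\le T-1$ and to $0$ for $t\ge T$.

\begin{lemma}\label{param}
Let $|q|_\infty\le2$ and $|p|_\infty\le4p_0$, and suppose that $\lambda=1$ or $|p|\ge p_0$. Then
\[
Rw(0)-\frac{i\hbar}2\int_0^T\chi(t)w(t)\,dt
\]
is negligible in $L^2(D)$.
\end{lemma}

\begin{proof}
We may assume that $\hbar$ is small. Put
\[
v=\frac i\hbar\int_0^T\chi w\,dt,\qquad r=\int_0^T\chi'w\,dt,
\]
so that $Hv=w(0)+r$. Let $\zeta$ be a fixed cutoff equal to $1$ on $D$ and within distance $1$ of all points $Q(\mu)$, $\mu\in\mathcal U$. Since $\zeta v$ has compact support, $\zeta v=R\mathcal L(\zeta v)$. The term $[\Delta,\zeta]v$ is negligible by Lemma \ref{profile}. By \eqref{res}, it therefore suffices to show that $R(\zeta r)$ is negligible on $D$.

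\emph{Case 1: $|E|\ge e_0$.} This includes the case $|p|\ge p_0$. We have $r=F(H/\hbar)w(0)$, where
\[
F(\sigma)=\int\chi'(t)e^{-it\sigma}\,dt=O(\exp(-c|\sigma|^{1/s})).
\]
In the variable $z$ at time $0$, the operator $\hbar^{-1/2}(H-E)$ becomes
\[
-ip\cdot\nabla+\nabla V(q)\cdot z+\sqrt\hbar\,(-\tfrac12\Delta+W).
\]
Its coefficients are uniformly Gevrey on the support of $g$. Hence
\[
\|(H-E)^kw(0)\|_{L^2}\le C(C\sqrt\hbar\,k^{2s})^k .
\]
Take $k$ to be a small multiple of $\hbar^{-1/(4s)}$. By the spectral theorem, the part of $w(0)$ with $|H-E|\ge e_0/2$ is negligible. On the remaining part $|H|\ge e_0/2$, and there $F(H/\hbar)$ is negligible. So $r$ is negligible.

\emph{Case 2: $\lambda=1$ and $|E|<e_0$.} By \eqref{resid} it suffices to show that $R_0(\zeta w(t))$ is negligible on $D$ for $T-1\le t\le T$. Let $Z=\hbar^{-1/4}$. By Lemma \ref{profile}, we may replace $\zeta$ by $\zeta_0(z/Z)$, where $\zeta_0$ is a Gevrey cutoff equal to $1$ near $0$ and supported in the unit ball.

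Fix $x\in D$. Since $|P|\le2$, \eqref{escape} gives $|Q-x|\ge1$. It also gives $|P+e|\ge1$, where $e=(Q-x)/|Q-x|$. The kernel of $R_0$ at distance $\varrho$ has the form $e^{i\omega\varrho}m(\varrho)$. By the Hankel function formula, $m$ is holomorphic and $O(\omega^d)$ for $\operatorname{Re}\varrho\ge1/4$. For $\varrho(z)=|Q-x+\sqrt\hbar z|$, continued analytically to complex $|z|\le2Z$, we have
\[
\omega\varrho(z)=\omega|Q-x|+\hbar^{-1/2}e\cdot z+\nu(z).
\]
Here $\nu$ is holomorphic, real for real $z$, and $|\nabla\nu|\le CZ$. The value at $x$ is thus a constant of modulus $\hbar^{d/4}$ times
\[
\int e^{i(P+e)\cdot z/\sqrt\hbar}\,e^{i\nu(z)}m(\varrho(z))\,\zeta_0(z/Z)\psi(z;\mu)\,dz .
\]
Cauchy's estimate on discs of radius $1/Z$ bounds the derivatives of order $l$ of $e^{i\nu}m$ by $C\omega^d(CZl)^l$. Integrate by parts $k$ times in the direction $P+e$ and use Lemma \ref{profile}. The integral is at most $C\hbar^{-C}(C\sqrt\hbar Zk^s)^k$. This is negligible when $k$ is a small multiple of $\hbar^{-1/(4s)}$.
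\end{proof}

\subsection{The Green function and the nonhomogeneous problem}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\|f\|_{L^2(D)}=1$ and extend $f$ by zero. Let $\varphi_0(p)$ be a Gevrey cutoff equal to $1$ for $|p|\le p_0$ and supported in $|p|\le2p_0$. Put $\varphi_1(p)=\varphi_0(p/2)-\varphi_0(p)$, which is supported in $p_0\le|p|\le4p_0$. Write $\varphi^\hbar$ for the Fourier multiplier $\varphi(-i\hbar\nabla)$.

\emph{Step 1: frequency decomposition.} Put $\hbar_j=2^{-j}/\omega$, $\omega_*=(C_1M)^{4s}$ and $j_1=M+C_2$, with $C_1$ and then $C_2$ large. Let $j_0\ge0$ be the least integer with $\hbar_{j_0}\le1/\omega_*$. Let $\chi_*$ be a Gevrey cutoff equal to $1$ on $[-\frac32,\frac32]^d$ and supported in $(-3,3)^d$. Then
\begin{equation}\label{split}
f=\chi_*\varphi_0^{\hbar_{j_0}}f+\sum_{j=j_0}^{j_1-1}\chi_*\varphi_1^{\hbar_j}f+\chi_*\big(1-\varphi_0^{\hbar_{j_1}}\big)f .
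\end{equation}
The last term is $O(2^{-j_1})$ in $H^{-1}$. By \eqref{res} and duality, its image under $R$ has norm at most $2^{-M-2}$ in $L^2(D)$.

\emph{Step 2: the oscillatory terms.} Consider a term $\chi_*\varphi^\hbar f$ of the sum in \eqref{split}, or the first term if $j_0=0$. Here $\hbar=\hbar_j$ and $\lambda=2^{-j}$. The function
\[
\chi_\hbar(x)=\hbar^{-d/2}\int_{|q|_\infty\le2}g\big((x-q)/\sqrt\hbar\big)\,dq
\]
is uniformly bounded, equals $1$ on $[-\frac32,\frac32]^d$ and is supported in $(-3,3)^d$. The kernel of $\varphi^\hbar$ is negligible at distances at least $1/2$, so we may replace $\chi_*$ by $\chi_\hbar$. Now
\[
\chi_\hbar\varphi^\hbar f=(2\pi\hbar)^{-d}\hbar^{-d/4}\iint\varphi(p)\,w_{q,p}(0)\Big(\int_De^{ip\cdot(q-y)/\hbar}f(y)\,dy\Big)dq\,dp ,
\]
where $w_{q,p}$ is the packet \eqref{packet} and $|q|_\infty\le2$. Lemma \ref{param} applies to all packets that occur. Up to a negligible error, $R\chi_*\varphi^\hbar f$ is therefore given on $D$ by the kernel
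\begin{equation}\label{kernel}
\frac{i\hbar^{1-d/2}}{2(2\pi\hbar)^d}\int_{\mathcal U}\chi(t)\varphi(p)\,\psi\Big(\frac{x-Q}{\sqrt\hbar};\mu\Big)e^{i\omega2^j\Theta}\,d\mu,
\end{equation}
where
\[
\Theta=\mathcal S+P\cdot(x-Q)+p\cdot(q-y).
\]
There are $O(M)$ such terms, and $\hbar\le1/\omega_*$ in each. For $C_1$ large, the negligible errors sum to at most $2^{-M-2}$.

\emph{Step 3: reduction to polynomials.} We have $\hbar^{-1}\le2^B$, and $Q,\Theta$ depend on $j$ but not on $\omega$. Replace them by $B$-polynomials $\tilde Q,\tilde\Theta$ with accuracy $2^{-B}$. By Lemma \ref{profile}, the change in \eqref{kernel} can be made smaller than any prescribed $2^{-B}$.

Let $l$ be the integer with $2^{-l-1}<\sqrt\hbar\le2^{-l}$. By the decay of $\psi$, for a large enough integer $Z\le B$ we may restrict the integrand to
\[
\Omega_{j,l}=\big\{(x,y,\mu)\in D\times D\times\operatorname{int}\mathcal U:\ |x-\tilde Q(\mu)|_\infty<2^{-l}Z\big\}.
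\]
On this set $(x-\tilde Q)/\sqrt\hbar$ lies in $[-2Z,2Z]^d$. By Lemmas \ref{poly} and \ref{profile}, we can replace $\chi\varphi\psi$ on $[-2Z,2Z]^d\times\mathcal U$ by a polynomial of degree at most $B$ with coefficients at most $2^B$.

The integrand now belongs to $V^\flat_\omega$ of the polynomial system formed by the pairs $(\Omega_{j,l},2^j\tilde\Theta)$ with $j,l\le CM$. This system has complexity $B$ and does not depend on $\omega$. Proposition \ref{integ} integrates out $\mu$. It gives a polynomial system on $D\times D$ that approximates the sum of the kernels \eqref{kernel} within $2^{-M-2}$ in $L^2(D\times D)$. This norm dominates the operator norm.

\emph{Step 4: the low-frequency term.} Suppose that $j_0>0$. Then $\omega<\omega_*$, and $\hbar=\hbar_{j_0}$ satisfies $\hbar^{-1}<2\omega_*\le B$. The operator $R\chi_*\varphi_0^\hbar$ has kernel $(RF_y)(x)$, where
\[
F_y(x)=\chi_*(x)\hbar^{-d}\check\varphi_0\big((x-y)/\hbar\big)
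\]
and $\check\varphi_0$ is the inverse Fourier transform. We have $|\partial_{x,y}^\alpha F_y|\le B(B|\alpha|^s)^{|\alpha|}$.

Let $F=\partial_y^\beta F_y$ and $u=RF$. Then $u=R_0(F+\omega^2bu)$, where the function in parentheses has compact support, and $R_0$ commutes with derivatives. With norms in $L^2((-3,3)^d)$, \eqref{res} for $R_0$ gives
\[
\|\nabla\partial^\alpha u\|\le C\|\partial^\alpha F\|+C\omega_*^2\sum_{\gamma\le\alpha}\binom\alpha\gamma\|\partial^\gamma b\|_\infty\|\partial^{\alpha-\gamma}u\| .
\]
Fix $k$ and let $\rho=C_3\omega_*^2k^s$ with $C_3$ large. For $|\alpha|\le k$ we have $\sum_\gamma\binom\alpha\gamma\|\partial^\gamma b\|_\infty\rho^{-|\gamma|}\le C$. Starting from $\|u\|\le C\|F\|$, induction on $|\alpha|$ yields
\[
\|\partial^\alpha u\|\le C\rho^{|\alpha|}\max_{|\alpha'|\le k}\rho^{-|\alpha'|}\|\partial^{\alpha'}F\|,\qquad|\alpha|\le k .
\]
By Sobolev's inequality, the kernel satisfies the hypothesis of Lemma \ref{poly} on $\overline D\times\overline D$. It is therefore within $2^{-M-2}$ in $L^2(D\times D)$ of a polynomial of degree at most $B$ with coefficients at most $2^B$. Adding the pair $(D\times D,0)$ to the system completes the proof.
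\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We have $\|f\|_{L^2}\le2^B$. Apply Theorem \ref{thm2} with $B+M+1$ in place of $M$. The product $k_\omega(x,y)f(y)$ belongs to $V_\omega^\flat$ of a polynomial system of complexity $B$, obtained by intersecting the sets and adding the phases of $\mathfrak G$ and $\mathfrak F$. Now integrate out $y$ by Proposition \ref{integ}.
\end{proof}

\subsection{Very high frequencies}

It remains to remove the dependence on $\log\omega$ for the field \eqref{total}. Consider one integral \eqref{maslov}, and put
\[
\Pi(Y)=(x',-\nabla_\eta G),\qquad J=\det D\Pi,\qquad\tau(Y)=G-\eta\cdot\nabla_\eta G .
\]
Thus $\Pi$ is the projection of $\Lambda$ to the $x$ variable. Since $d\tau=p\cdot dx$ on $\Lambda$, the composition of $\tau$ with any local inverse of $\Pi$ solves \eqref{eik}.

\begin{lemma}\label{sub}
For $0<\delta<1$, we have $|\{Y\in U:|J(Y)|\le\delta\}|\le C\delta^{1/d}$.
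\end{lemma}

\begin{proof}
In the ray coordinates $(t,y)$ on $\Lambda$, $|J|$ is comparable to $|\det\mathcal Q|$, where $\mathcal Q=\partial Q/\partial(t,y)$. This matrix solves $\ddot{\mathcal Q}=\frac12\nabla^2\xi(Q)\mathcal Q$ and is the identity for $t\le-1$. Hence $\mathcal Q^T\dot{\mathcal Q}$ is symmetric, and $\mathcal Q$ and $\dot{\mathcal Q}$ have no common null vector.

At any time $t_0$, the matrix $\dot{\mathcal Q}$ therefore maps $\ker\mathcal Q$ isomorphically onto $(\operatorname{ran}\mathcal Q)^\perp$. So $\det\mathcal Q$ vanishes at $t_0$ to the exact order $\dim\ker\mathcal Q\le d$ in $t$. By compactness, $U$ is covered by finitely many boxes in $(t,y)$, on each of which $|\partial_t^k\det\mathcal Q|\ge c$ for some $k\le d$. If $k\geq1$, the one-dimensional sublevel estimate \cite{CCW} bounds the measure of $\{t:|\det\mathcal Q|\le C\delta\}$ by $C\delta^{1/k}$. If $k=0$, this set is empty for small $\delta$. Integrate in $y$.
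\end{proof}

\begin{proposition}\label{high}
There is a constant $C_0$ such that for each $L\ge1$ the following holds. There is a GOPW system on $D$ of complexity at most $CL^\kappa$, whose phases $\tau_j$ solve \eqref{eik}, and there are amplitudes $a_j$ independent of $\omega$, such that
\[
\Big\|u_\omega-\sum_j\one_{\Omega_j}a_je^{i\omega\tau_j}\Big\|_{L^2(D)}\le2^{-L}\qquad\text{for all }\omega\ge2^{C_0L}.
\]
\end{proposition}

\begin{proof}
Let $\delta=2^{-M}$ with $M$ large. It suffices to approximate each integral \eqref{maslov}, using a system of complexity $B$, with error
\begin{equation}\label{goal}
C\delta^{1/(2d)}+C\omega^{-1}\delta^{-C}.
\end{equation}
We then take $M$ to be a large multiple of $L$.

Let $r$ be a large integer depending only on $d$. Let $\varrho=\delta^{C_1}$, where the integer $C_1$ is fixed in Step 2. By Lemma \ref{poly}, choose polynomials $\tilde\Pi,\tilde J,\tilde a$ within $\varrho^{2d+2}$ of $\Pi,J,a$ in $C^r(U)$, the first two being $B$-polynomials.

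We use the following form of the inverse function theorem. If $Y\in U$ and $|J(Y)|\ge\delta/2$, then $\Pi$ is injective on the ball of radius $c\delta$ about $Y$, and $\|D\Pi^{-1}\|\le C/\delta$ there. If also $|\Pi(Y)-x|\le c'\delta^2$, this ball contains exactly one point $Y^*=Y^*(x,Y)$ with $\Pi(Y^*)=x$, and
\begin{equation}\label{star}
|Y^*-Y|\le C\delta^{-1}|\Pi(Y)-x| .
\end{equation}
The point $Y^*$ is locally constant in $Y$ and smooth in $x$.

\emph{Step 1: removing the caustic.} Let $\vartheta\in C^r(\R;[0,1])$ vanish on $[-1,1]$, equal $1$ outside $[-2,2]$, and be a polynomial on each of the two remaining intervals. Put $a_\delta=a\,\vartheta(\tilde J/\delta)$. By Plancherel's theorem in $x''$ and Lemma \ref{sub},
\[
\|\mathcal I[a-a_\delta]\|_{L^2(\R^d)}=\|a-a_\delta\|_{L^2}\le C\delta^{1/(2d)}.
\]
Let $\varsigma(Y)$ be the signature of $\nabla_\eta^2G$. Stationary phase gives, uniformly on $D$,
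\begin{equation}\label{sp}
\mathcal I[a_\delta](x)=\sum_{\Pi(Y)=x}F(Y)e^{i\omega\tau(Y)}+O(\omega^{-1}\delta^{-C}),\qquad F=a_\delta|J|^{-1/2}e^{i\pi\varsigma/4}.
\end{equation}

We check that the remainder is indeed polynomial in $\delta^{-1}$. The gradient of the phase in $\eta$ has length $|\Pi(Y)-x|$. The critical points with $|J|\ge\delta/2$ are $c\delta$-separated, so there are at most $C\delta^{-d}$ of them. Cut off around each at radius $\delta^3$. On the rest of the support of $a_\delta$ the gradient is at least $c\delta^4$, by \eqref{star}, and repeated integration by parts gives the stated bound. Near a critical point $\eta_0$, write the phase as a constant plus $\frac12\langle\mathsf H(\eta)(\eta-\eta_0),\eta-\eta_0\rangle$, with $\mathsf H$ symmetric. The substitution
\[
\eta\mapsto\big(\mathsf H(\eta_0)^{-1}\mathsf H(\eta)\big)^{1/2}(\eta-\eta_0)
\]
makes it quadratic. This map, its inverse and the amplitude have derivatives up to order $r$ bounded by $C\delta^{-C}$, and $\|\mathsf H(\eta_0)^{-1}\|\le C/\delta$. Fresnel's formula then gives \eqref{sp}.

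\emph{Step 2: writing the sum over rays as an integral.} Let $\varrho$ be much smaller than $\delta^2$. Around each $Y$ that contributes to \eqref{sp}, the local preimage of the cube $\{|\,\cdot-x|_\infty<\varrho\}$ has measure $(2\varrho)^d$ with respect to $|J|\,dY$. The sum in \eqref{sp} therefore equals
\[
(2\varrho)^{-d}\int F(Y^*)e^{i\omega\tau(Y^*)}|J(Y)|\,dY,
\]
the integral being over those $Y\in U$ with $|J(Y)|\ge\delta/2$ and $|\Pi(Y)-x|_\infty<\varrho$. This set has measure at most $C\varrho^d\delta^{-d-1}$.

By \eqref{star}, replacing $F(Y^*)|J(Y)|$ by
\[
\tilde F(Y)=\tilde a\,\vartheta(\tilde J/\delta)\,|\tilde J|^{1/2}e^{i\pi\varsigma/4}
\]
changes the result by $O(\varrho\delta^{-C})$, with an exponent independent of $C_1$. Fix $C_1$ so that this is $O(\delta)$. Next replace $\Pi$ by $\tilde\Pi$ in the domain of integration. This changes a subset of $D\times U$ of measure $O(\varrho^{2d+2})$, so the error in $L^2(D)$ is $O(\varrho)$. Neither replacement affects the phase, so both errors are uniform in $\omega$. We are left with
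\begin{equation}\label{tube}
(2\varrho)^{-d}\int\one_\Sigma(x,Y)\tilde F(Y)e^{i\omega\tau(Y^*(x,Y))}\,dY,
\end{equation}
where $\Sigma=\{(x,Y)\in D\times U:|\tilde\Pi(Y)-x|_\infty<\varrho,\ |\tilde J(Y)|>\delta\}$.

\emph{Step 3: decomposition into cells.} We may assume that $U$ has dyadic corners. Apply Lemma \ref{cells}, on a cube containing $D\times U$, to the polynomials defining $\Sigma$ and to $\tilde J$ and $\tilde J\pm2\delta$. Take the exceptional measure to be $\varrho^{2d+2}$, which again costs $O(\varrho)$ in $L^2(D)$.

Let $(x,Y)=(X'(y),X''(y,y''))$ be a chart whose cell lies in $\Sigma$, and let $K=X'(I^d)$. On this cell $\varsigma$ is constant and $\vartheta(\tilde J/\delta)$ is a polynomial. Moreover $\tilde J\circ X''$ has no zeros on $\D^{2d}$. So $\tilde F\circ X''$ extends holomorphically to $\D^{2d}$, with bound $2^B$. The fibre of the cell over $x\in K$ is connected, so $Y^*(x,\cdot)$ is constant on it. The contribution of the cell to \eqref{tube} is therefore
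\[
\one_K(x)\,A(y)\exp\big(i\omega\tau(Y^*(x,X''(y,0)))\big),\qquad x=X'(y),
\]
where
\[
A(y)=(2\varrho)^{-d}\int_{I^d}(\tilde F\circ X'')\prod_{j>d}\beta_j\,dy'' .
\]
The function $A$ is holomorphic, bounded by $2^B$ and independent of $\omega$.

Apply Lemma \ref{inv} to $X'$ with accuracy $2^{-B}$. If this is small enough, the function
\[
\tau_K(x)=\tau\big(Y^*(x,X''(\Xi(x),0))\big)
\]
is defined on $K^*$. It is locally the composition of $\tau$ with an inverse of $\Pi$, so it solves \eqref{eik}. On $K\cap K^*$ the points $X''(\Xi(x),0)$ and $X''(y,0)$ are within $\varrho$ of each other, and so have the same $Y^*$. There $\tau_K$ agrees exactly with the phase of the cell.

Finally, replace $\one_KA(y)$ by $\one_{K^*}\tilde A\circ\Xi$, with a polynomial $\tilde A$ from Lemma \ref{poly}. The error, summed over all cells, can be made at most $\delta$ in $L^2(D)$, uniformly in $\omega$. This proves \eqref{goal}.
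\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $\omega\ge2^{C_0L}$ use Proposition \ref{high}. For $\omega\le2^{C_0L}$, approximate $b$ uniformly on $D$ by a polynomial $\tilde b$ within $c\,2^{-(2C_0+1)L}$, using Lemma \ref{poly}. By \eqref{res}, replacing $b$ by $\one_D\tilde b$ in \eqref{total} changes $u_\omega$ by at most $2^{-L-1}$. The source $\omega^2\one_D\tilde b\,e^{i\omega x_1}$ lies in $V^\flat_\omega(\mathfrak F)$, where $\mathfrak F$ consists of the single pair $(D,x_1)$ and has complexity polynomial in $L$. Apply Theorem \ref{thm3} and add the pair $(D,x_1)$ for the incident wave. The union of this system with that of Proposition \ref{high} is $\Sy_L$.

The last assertion follows because $\dim V_\omega(\Sy_L)$ is polynomially bounded in $L$. Small values of $N$ are covered by the bound $\|u_\omega\|_{L^2(D)}\le C$, which follows from \eqref{maslov} and Plancherel's theorem.
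\end{proof}

\section{Variational formulation and error estimates}\label{s4}

The functions in $V_\omega(\Sy)$ are discontinuous, so we use a formulation posed in $L^2(D)$. The Lippmann--Schwinger equation is
\[
\mathcal Au=F,\qquad\mathcal A=I-\omega^2R_0b .
\]
Here $F=R_0f$ for the problem \eqref{helm} with $f\in L^2(D)$, and $F=e^{i\omega x_1}$ for the field \eqref{total}. This equation contains the radiation condition exactly and needs no interface terms. The discrete problem is to find $u_N\in V_\omega(\Sy)$ such that
\begin{equation}\label{ls}
(\mathcal Au_N,\mathcal Av)_{L^2(D)}=(F,\mathcal Av)_{L^2(D)}\qquad\forall v\in V_\omega(\Sy).
\end{equation}

\begin{theorem}\label{thm4}
Problem \eqref{ls} has a unique solution for every $\omega\ge1$ and every system $\Sy$, and
\begin{equation}\label{qo}
\|u-u_N\|_{L^2(D)}\le C\omega\|F-\mathcal Au_N\|_{L^2(D)}\le C\omega^2\inf_{v\in V_\omega(\Sy)}\|u-v\|_{L^2(D)} .
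\end{equation}
Let $0<\varepsilon<1/2$.
\begin{itemize}
\item[(i)] For a source $f\in V^\flat_\omega(\mathfrak F)$, with $\mathfrak F$ polynomial of complexity $M$, the method achieves the error $\varepsilon$ with a number of unknowns polynomial in $M+\log(\omega/\varepsilon)$.
\item[(ii)] For the plane wave problem there are a threshold $\omega_\varepsilon\le\varepsilon^{-C}$ and a system, whose complexity is polynomial in $\log(1/\varepsilon)$ alone, such that \eqref{ls} achieves the error $\varepsilon$ for all $\omega\le\omega_\varepsilon$. For $\omega\ge\omega_\varepsilon$ the explicit sum of Proposition \ref{high} achieves it.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{resid}, $\mathcal A^{-1}=I+\omega^2Rb$ on $L^2(D)$. By \eqref{res}, both $\mathcal A$ and $\mathcal A^{-1}$ have norm at most $C\omega$. So $u_N$ is the unique minimizer of $\|\mathcal A(u-v)\|_{L^2(D)}$ over $V_\omega(\Sy)$, and \eqref{qo} follows.

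For (i), apply Theorem \ref{thm3} with $M+2\log_2\omega+\log_2(1/\varepsilon)+C$, rounded up, in place of $M$. For (ii), let $L=\lceil\log_2(1/\varepsilon)\rceil$ and $\omega_\varepsilon=2^{C_0L}$. Use the system $\Sy_{L'}$ of Theorem \ref{thm1} with $L'\ge(2C_0+1)L+C$.
\end{proof}

\begin{remark}
The first inequality in \eqref{qo} holds for any function in place of $u_N$, so it is an a posteriori bound. The factor $\omega^2$ in the second is harmless for the count of unknowns only because the convergence is exponential. We do not claim that \eqref{ls} is quasi-optimal with a constant independent of $\omega$.
\end{remark}

\section{Conclusion}

In every nontrapping Gevrey medium, and whatever the structure of its caustics, GOPW spaces with a fixed curved mesh and fixed phases approximate scattered plane waves with error $C\exp(-cN^\gamma)$, uniformly in the frequency. The Green function, and the waves radiated by piecewise GOPW sources, have representations of the same form whose size is polylogarithmic in the frequency and the accuracy.

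These results count degrees of freedom. We have not estimated the cost of assembling \eqref{ls} or the conditioning of the monomial basis, and we report no numerical experiments. It remains to find the best exponent $\gamma$, and to treat trapping media, material interfaces and the impedance boundary condition used in \cite{HW}.

\end{document}
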